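\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathcal H^n}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{MCP meets Busemann}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a locally Busemann convex space with the measure contraction property $MCP(K,N)$ is a topological manifold with boundary. Neither noncollapsing nor geodesic completeness is assumed, which settles a problem of Fujioka and Tashiro. The interior is a $C^{1,1/2}$ manifold with a H\"older continuous Finsler metric, and the measure has a locally Lipschitz density. We also prove that an $RCD(K,N)$ space with locally unique geodesics is a manifold with boundary.
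\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a convex body of an $n$-dimensional normed space, a homothety of ratio $t$ multiplies distances by $t$ and volumes by $t^n$. Turning the first equality into an upper bound leads to Busemann's notion of nonpositive curvature. Turning the second into a lower bound leads to the measure contraction property of Ohta and Sturm \cite{Oh,St}, a weak form of a lower Ricci curvature bound. We show that the two inequalities together force a manifold structure.

\begin{theorem}\label{main}
Let $(X,d,m)$ satisfy $MCP(K,N)$ locally, with $N<\infty$. Suppose that $X$ is locally Busemann convex, or that it has curvature bounded above in the sense of Alexandrov. Then:
\begin{enumerate}
\item $X$ is a topological manifold with boundary, of some dimension $n\le N$. Its interior $\Int X$ is convex and has full measure.
\item $\Int X$ has a $C^{1,1/2}$ atlas in which $d$ is induced by a locally $\frac12$-H\"older field of norms.
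\item On $\Int X$ we have $m=\theta\Hn$, where $\theta$ is positive and locally Lipschitz.
\end{enumerate}
\end{theorem}

For locally Busemann convex spaces, Fujioka and Tashiro proved (1) when $m=\mathcal H^N$ \cite[Theorem 1.5]{FT}. They also treated spaces which are geodesically complete or are already known to contain a manifold point. They left the general case open, expecting it to hold \cite[Remark 1.6]{FT}, and they asked whether the interior carries a Finsler metric. Theorem~\ref{main} answers both questions.

The subject goes back to Kapovitch and Ketterer \cite{KK}, who combined the stronger conditions $CD(K,N)$ and $CAT(\kappa)$. For that class Kapovitch, Kell and Ketterer \cite{KKK} obtained the manifold structure and a continuous Riemannian metric. Honda and Zhang \cite{HZ} then showed that the metric and the weight are locally Lipschitz. Normed tangent cones and Finsler structures on Busemann G-spaces, where unique extension of geodesics is an axiom, are studied by Andreev \cite{An} and by Fujioka and Gu \cite{FG}. Without an upper curvature bound, Li \cite{Li} proved that $MCP(K,N)$ spaces of finite $N$-density are rectifiable, improving \cite{MMR}. That result does not apply when $n<N$.

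Our proof uses very little of the upper curvature bound. If $p$ and $x$ are joined by a unique geodesic, let $\Phi^p_t(x)$ be its point at distance $t\,d(p,x)$ from $p$.

\begin{definition}
Let $\Lambda\ge1$. An open set $U\subset X$ is \emph{$\Lambda$-tame} if any two of its points are joined by a unique geodesic of $X$, and for all $p\in U$ and $0<t\le 1$
\begin{align}
d(\Phi^p_t(x),\Phi^p_t(y))&\le t^{-\Lambda}d(x,y) &&\text{for } x,y\in U,\tag{L}\label{L}\\
m(A')&\ge t^{\Lambda}m(A)&&\text{for Borel sets } A\subset U,\ A'\supset\Phi^p_t(A).\tag{M}\label{M}
\end{align}
We call $X$ \emph{locally tame} if every point has a $\Lambda$-tame neighborhood for some $\Lambda$.
\end{definition}

Busemann convexity gives \eqref{L} with the factor $t$. Condition \eqref{L} itself allows homotheties to increase distances.

\begin{theorem}\label{tame}
The conclusions of Theorem~\ref{main}, apart from the bound $n\le N$, hold for every locally tame space.
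\end{theorem}

Since the estimates are scale invariant, they also give a rigidity statement. For Busemann convex $MCP(0,N)$ spaces it is \cite[Theorem 1.1]{FT}.

\begin{corollary}\label{rigid}
If $X$ itself is $\Lambda$-tame and has empty boundary, then it is isometric to a normed space and $m$ is a multiple of $\Hn$.
\end{corollary}

For $RCD$ spaces the topological conclusion holds without \eqref{L}. The next theorem extends the manifold theorem of \cite{KKK}. It complements the theory of $RCD$ spaces with positive injectivity radius in \cite{HZ}, since it assumes no extendability of geodesics.

\begin{theorem}\label{rcd}
A locally uniquely geodesic $RCD(K,N)$ space with $N<\infty$ is a topological manifold with boundary. Its interior is convex and has full measure.
\end{theorem}

Neither assumption of Theorem~\ref{main} can be dropped. A tripod is Busemann convex. There are $MCP$ spaces of nonconstant dimension \cite{KR}, and the Heisenberg group is $MCP(0,5)$ \cite{Ju} but is not Finsler. We do not claim that the exponent $\frac12$ is optimal. The regularity in (3) is optimal, by the following example.

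\begin{example}
Let $X$ be a convex body of diameter at most $1$ in a strictly convex normed $n$-space. Let $m=e^f\Hn$, where $f$ is any $L$-Lipschitz function. For compact $A$,
\[
m(\Phi_t^p(A))\ge t^ne^{-L(1-t)}m(A)\ge t^{n+L}m(A).
\]
So $X$ is Busemann convex and $MCP(0,n+L)$.
\end{example}

The proof has a topological part and a metric part. The first finds an open dense set on which geodesics extend by a locally uniform amount. For $CAT(\kappa)$ spaces, points with this extension property are found using Kleiner's dimension theory, see \cite{LS,KKK}. That theory is not available here, and we replace it by a homological argument.

The second part develops an idea from the splitting theorem of Kapovitch and Ketterer \cite[Proposition 6.5]{KK}. There the upper curvature bound places a set of intermediate points inside a ball, while the lower bound gives this set the volume of the ball. So the set fills the ball. In our situation, a homothety of ratio $e^{-s}$ carries the normalized measure of an $R$-ball to that of another $R$-ball, up to an error $O(s)$ which is \emph{independent of $R$}.

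We apply this to averages of distance functions over $R$-balls. Such averages were used by Otsu and Shioya \cite{OS} on Alexandrov spaces. Here they embed a ball of radius $R^2$ into $\ell^\infty$ so that homotheties with distant centers become translations, up to a relative error $O(R)$. Any two nearby points are related by a single such homothety. Hence the translation vectors almost form a linear subspace, and the projection to this subspace is a chart.

Section~\ref{sec:prelim} collects the basic volume estimates. Sections~\ref{sec:top} and~\ref{sec:charts} contain the two parts just described. Theorems~\ref{main} and~\ref{tame} and Corollary~\ref{rigid} are proved in Section~\ref{sec:main}, and Theorem~\ref{rcd} in Section~\ref{sec:rcd}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
Throughout, $X$ is a proper geodesic space with more than one point, and $m$ is a Radon measure of full support. Properness is automatic for complete geodesic spaces with local $MCP(K,N)$. Geodesics are minimizing and have constant speed. In particular, an extension of a geodesic is required to be minimizing. We write $B_r(x)$ and $S_r(x)$ for open balls and spheres, and $d_p=d(p,\cdot)$.

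If any two points of an open set $U$ are joined by a unique geodesic, then $\Phi_t^p(x)$ is continuous on $[0,1]\times U\times U$, by the Arzel\`a--Ascoli theorem. Hausdorff measure is normalized so that a ball of radius $r$ in a normed $n$-space has measure $\omega_nr^n$.

\subsection{Curvature conditions}
A geodesic space is \emph{Busemann convex} if $t\mapsto d(\gamma(t),\eta(t))$ is convex for any two geodesics $\gamma,\eta$. It is \emph{locally} Busemann convex if every point has a neighborhood with this property. On small balls, geodesics are then unique and $\Phi^p_t$ is $t$-Lipschitz. On small balls of a space with curvature bounded above, geodesics are unique and $\Phi^p_t$ is $1$-Lipschitz, by comparison with a sphere. So \eqref{L} holds in both cases.

The condition $MCP(K,N)$ becomes weaker when $K$ decreases or $N$ increases. For $K<0$ and $N>1$, and where geodesics are unique, it says that
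\[
m(\Phi_t^p(A))\ge\int_A t\left(\frac{\sinh(t a\, d_p)}{\sinh(a\, d_p)}\right)^{N-1}dm,\qquad a=\sqrt{\frac{-K}{N-1}},
\]
for compact $A$ \cite[Lemma 2.3]{Oh}. It holds \emph{locally} if every point has a convex neighborhood satisfying it. Since $\sinh(tl)\ge t^{\,l\coth l}\sinh l$, it implies \eqref{M} on small balls. Thus the spaces in Theorem~\ref{main} are locally tame.

\subsection{Volumes of balls and branching}
Tameness is invariant under rescaling of the metric. Suppose $B_{100}(o)$ is $\Lambda$-tame, and put $\Lambda'=\Lambda+\Lambda^2$. For $p,x\in B_{10}(o)$, $r\le10$ and $0<t\le1$ we have
\begin{align}
m(B_{tr}(x))&\ge t^\Lambda m(B_r(x)),\label{BG}\\
m(B_r(\Phi^p_t(x)))&\ge t^{\Lambda'}m(B_r(x)).\label{vol}
\end{align}
The first inequality is \eqref{M} with center $x$. The second follows from the first and \eqref{M}, because $\Phi^p_t$ maps $B_{t^\Lambda r}(x)$ into $B_r(\Phi_t^p(x))$. By \eqref{BG}, a locally tame space is locally doubling. Its compact subsets therefore have finite Hausdorff dimension, and hence finite topological dimension.

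The next lemma is essentially \cite[Proposition 6.9]{KK}. We repeat the argument because \eqref{L} is weaker than the assumption made there.

\begin{lemma}\label{nonbranching}
A locally tame space is non-branching.
\end{lemma}

\begin{proof}
Suppose $\gamma_1,\gamma_2\colon[0,1]\to X$ branch at $z=\gamma_i(t_0)$, where $0<t_0<1$. After shortening and rescaling, they lie in $B_1(z)$ and $B_{100}(z)$ is $\Lambda$-tame. By uniqueness of geodesics, the points $y_i=\gamma_i(t_1)$ are distinct for every $t_1\in(t_0,1)$. Put
\[
p=\gamma_i(0),\qquad t=\frac{t_0}{t_1},\qquad s=\frac{1-t_1}{1-t_0}.
\]
Then $z=\Phi^p_t(y_i)$ and $y_i=\Phi_s^{\gamma_i(1)}(z)$. For small $r$ the two balls $B_{t^\Lambda r}(y_i)$ are disjoint, and $\Phi^p_t$ maps both into $B_r(z)$. By \eqref{M}, \eqref{BG} and \eqref{vol},
\[
m(B_r(z))\ge t^{\Lambda'}\big(m(B_r(y_1))+m(B_r(y_2))\big)\ge 2(st)^{\Lambda'}m(B_r(z)).
\]
This is impossible when $t_1$ is close to $t_0$.
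\end{proof}

\section{Local homology and extension of geodesics}\label{sec:top}

In this section we assume only that
\begin{equation}\label{top}
\begin{gathered}
\text{$X$ is locally uniquely geodesic and non-branching,}\\
\text{and its compact subsets are finite-dimensional.}
\end{gathered}
\end{equation}
If geodesics between points of $U$ are unique, then $\Phi_t^p\colon U\to X$ is injective for $p\in U$ and $t>0$.

Call $x\in X$ \emph{inner} if the singular homology $H_*(X,X\setminus\{x\})$ is nonzero. The following Mayer--Vietoris argument is known from the theory of homological $Z$-sets, cf.\ \cite{BCK}.

\begin{lemma}\label{dense}
Inner points are dense in $X$.
\end{lemma}

\begin{proof}
Suppose a nonempty open set $O$ contains no inner point. We claim that $H_*(W,W\setminus A)=0$ for every compact $A\subset O$ and every open $W\subset X$. Taking for $A$ a closed ball and for $W$ its interior then gives the contradiction $H_0(W)=0$.

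We use induction on $\dim A$, starting with the empty set. Let $c$ be a relative cycle of $(W,W\setminus A)$, and let $a\in A$. By excision $H_*(W,W\setminus\{a\})=0$. So $c$ is homologous in $W$ to a chain which misses $a$, and hence misses a neighborhood of $a$.

We can therefore cover $A$ by relatively open sets $G_1,\dots,G_k$ such that $[c]=0$ in each $H_*(W,W\setminus\overline G_j)$, and such that their boundaries in $A$ have dimension less than $\dim A$. The compact sets $A_j=\overline G_j\setminus(G_1\cup\dots\cup G_{j-1})$ cover $A$. Put $A_j'=A_1\cup\dots\cup A_{j}$. Then $A'_{j-1}\cap A_j$ lies in the union of the boundaries, so its dimension is less than $\dim A$. By the induction hypothesis and the Mayer--Vietoris sequence, the map
\[
H_*(W,W\setminus A'_j)\to H_*(W,W\setminus A'_{j-1})\oplus H_*(W,W\setminus A_j)
\]
is injective. It follows successively that $[c]=0$ in $H_*(W,W\setminus A'_j)$ for all $j$. Since $A_k'=A$, the claim holds.
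\end{proof}

\begin{lemma}\label{extend}
Let $U$ be an open set any two points of which are joined by a unique geodesic, and let $x\in U$ be inner. There is $\eps>0$ such that every $y\in B_\eps(x)$ is inner, and for every $p\in U\setminus\{y\}$ the geodesic $[py]$ extends by length $\eps$ beyond $y$.
\end{lemma}

\begin{proof}
Choose a chain $c$ in $U$ representing a nonzero class in $H_*(X,X\setminus\{x\})$. Choose $\eps$ so that $B_{3\eps}(x)$ lies in $U$ and misses $\partial c$. Let $S$ be the set of points $y\in B_{3\eps}(x)$ for which $[c]\ne0$ in $H_*(X,X\setminus\{y\})$.

\emph{Claim:} If $y\in S\cap B_\eps(x)$, $p\in U\setminus\{y\}$ and $0<l\le\eps$, then $[py]$ extends by length $l$ to a point of $S$.

Put $t=d(p,y)/(d(p,y)+l)$. If $\Phi^p_s(w)=y$ with $t\le s\le1$, then $d(w,y)\le l$. So the homotopy $\Phi_s^p$ keeps $\partial c$ away from $y$, and
\[
[(\Phi^p_t)_*c]=[c]\neq0\quad\text{in }H_*(X,X\setminus\{y\}).
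\]
In particular $y=\Phi^p_t(y')$ for some $y'\in U$, which gives the extension. Since $\Phi^p_t$ is injective, it is a map of pairs $(U,U\setminus\{y'\})\to(X,X\setminus\{y\})$. Hence $y'\in S$, and the claim is proved.

It remains to see that $B_\eps(x)\subset S$. Given $y\in B_\eps(x)\setminus\{x\}$, use the claim to extend $[yx]$ beyond $x$ to a point $p$. By the claim again, $[px]$ extends by length $d(x,y)$ to a point of $S$. As $X$ is non-branching, this point is $y$.
\end{proof}

The next proposition passes from inner points to all points. The radial description of the boundary follows the approach of \cite{KKK,FT}.

\begin{proposition}\label{boundary}
Suppose that every inner point $z$ has a neighborhood homeomorphic to $\R^{n}$, for some $n=n(z)$, and that $S_r(z)$ is an $(n-1)$-manifold without boundary for all small $r$. Then $X$ is a manifold with boundary, $\Int X$ is the set of inner points, and $\Int X$ is convex. If \eqref{M} holds locally, then $m(\partial X)=0$.
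\end{proposition}

\begin{proof}
Let $U$ be a ball such that geodesics between points of the concentric ball $10U$ are unique.

\textbf{1.} Let $z\in U$ be inner, and let $W\subset U$ be an open neighborhood of $z$ homeomorphic to $\R^n$. Take $p\in U$ and $0<t\le1$. Choose $s>0$ with $\Phi^z_s(2U)\subset W$. The map $\Phi^z_s\circ\Phi^p_t\colon W\to W$ is continuous and injective, so it is open by invariance of domain. Since $\Phi^z_s$ is continuous and injective on $2U$, the map $\Phi^p_t\colon W\to X$ is open as well. Thus $\Phi^p_t(z)$ is an $n$-manifold point, and in particular it is inner.

Applying this to midpoints, we see that $n(z)$ is the same for all inner points of $U$. By Lemma~\ref{dense} and connectedness, it is constant on $X$. We also see that for any geodesic $\gamma\colon[0,1]\to X$, the set of $t\in(0,1)$ with $\gamma(t)$ inner is both open and closed. So the set of inner points is convex.

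\textbf{2.} Suppose $x\in U$ is not inner. Choose an inner point $z$ so close to $x$ that $\overline B_{2D}(z)\subset U$, where $D=d(z,x)$. Fix $r<D$ such that $\Sigma=S_r(z)$ is an $(n-1)$-manifold. The map
\[
P(w)=\big(\Phi^z_{r/d(z,w)}(w),\,d(z,w)\big)
\]
embeds the compact neighborhood $\{r\le d_z\le 2D\}$ of $x$ into $\Sigma\times\R$. Its image has the form $\{(\sigma,l):r\le l\le h(\sigma)\}$, and $h$ is upper semicontinuous by compactness.

If $r<l<h(\sigma)$, then $P^{-1}(\sigma,l)$ is an $n$-manifold point by step 1. By invariance of domain, $(\sigma,l)$ is then an interior point of the image. So $h$ is also lower semicontinuous. Since $x$ is not inner, $P(x)$ lies on the graph of $h$. Hence $x$ is a boundary point of a neighborhood homeomorphic to a half-space.

\textbf{3.} Let $Z\subset\partial X\cap U$ be compact and let $z\in U$ be inner. By step 1 and non-branching, the sets $\Phi^z_t(Z)$, $\frac12\le t\le1$, are pairwise disjoint. If \eqref{M} holds on $U$, each has measure at least $2^{-\Lambda}m(Z)$. They lie in a bounded set, so $m(Z)=0$.
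\end{proof}

\section{On homotheties and averages of distance functions}\label{sec:charts}

Throughout this section $X$ is locally tame and $o\in X$ is inner. By Lemma~\ref{extend} we can rescale so that
\begin{equation}\label{normalize}
\begin{gathered}
\text{$B_{100}(o)$ is $\Lambda$-tame, and every geodesic between two points}\\
\text{of $B_1(o)$ extends by length $3$ beyond its endpoint.}
\end{gathered}
\end{equation}
The letter $C$ and the symbol $O(\cdot)$ refer to constants depending only on $\Lambda$.

Put $Q=S_2(o)$, and $T^q_s=\Phi^q_{e^{-s}}$ for $q\in Q$ and $s\ge0$. Then $T^q_sT^q_{s'}=T^q_{s+s'}$ and
\begin{equation}\label{speed}
d(y,T_s^qy)=d_q(y)-d_q(T^q_sy)=(1-e^{-s})\,d(q,y).
\end{equation}
Since $1<d_q<3$ on $B_1(o)$, we have
\begin{equation}\label{speed2}
s\le d(y,T^q_sy)\le 3s\qquad\text{whenever } y,\,T^q_sy\in B_1(o).
\end{equation}
By \eqref{normalize}, a geodesic between points of $B_1(o)$ can be continued until it meets $Q$. Therefore
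\begin{equation}\label{trans}
\text{for all $y,y'\in B_1(o)$ there are $q\in Q$ and $s\ge0$ with $y'=T^q_sy$.}
\end{equation}
Together with \eqref{vol} and \eqref{speed2}, this shows that
\begin{equation}\label{loglip}
y\mapsto\log m(B_r(y))\ \text{ is $\Lambda'$-Lipschitz on $B_1(o)$, for every $r\le1$.}
\end{equation}

Let $\mu^R_y$ be the restriction of $m$ to $B_R(y)$, normalized to have mass one. For measures, $\|\cdot\|$ denotes the total variation norm. Part (i) of the next lemma is our quantitative form of the filling argument of \cite{KK}.

\begin{lemma}\label{fill}
Let $R\le1$.
\begin{itemize}
\item[(i)] If $y,T^q_sy\in B_1(o)$, then $\|(T^q_s)_*\mu^R_y-\mu^R_{T^q_sy}\|\le Cs$.
\item[(ii)] If $x,y\in B_1(o)$, then $\|\mu^R_x-\mu^R_y\|\le C\,d(x,y)/R$.
\end{itemize}
\end{lemma}

\begin{proof}
If two probability measures both dominate a measure of mass $1-\eta$, their distance is at most $2\eta$.

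(i) Write $T=T^q_s$, and let $\nu$ be the push-forward under $T$ of the restriction of $\mu^R_y$ to $B_{e^{-\Lambda s}R}(y)$. By \eqref{BG} its mass is at least $e^{-\Lambda^2s}$. By \eqref{L} it is concentrated on $B_R(Ty)$. By \eqref{M} we have $\nu\le e^{\Lambda s}m/m(B_R(y))$, so \eqref{loglip} gives $\nu\le e^{Cs}\mu^R_{Ty}$. Both measures in question thus dominate $e^{-Cs}\nu$.

(ii) We may assume $l=d(x,y)<R/2$. Both measures dominate the restriction of $m/m(B_{R+l}(x))$ to $B_{R-l}(x)$. By \eqref{BG} its mass is at least $\big(\frac{R-l}{R+l}\big)^\Lambda$.
\end{proof}

From now on $x\in B_{1/2}(o)$ and $\rho\le1/100$.

\begin{definition}
A map $G$ from $B_\rho(x)$ to a normed space is \emph{$\delta$-affine}, with \emph{velocities} $(g_q)_{q\in Q}$, if
\[
\|G(T^q_sy)-G(y)-sg_q\|\le\delta s\qquad\text{whenever } y,\,T^q_sy\in B_\rho(x).
\]
\end{definition}

\begin{lemma}\label{average}
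Let $(f_i)_{i\in I}$ be $1$-Lipschitz functions on $X$. Let $10\rho\le R\le 1/10$ and put $\delta=R+\rho/R$. Then the map
\[
F\colon B_\rho(x)\to\ell^\infty(I),\qquad F(y)=\Big(\int f_i\,d\mu^R_y-\int f_i\,d\mu^R_x\Big)_{i\in I},
\]
is $C\delta$-affine, with velocities $v_q$ of norm at most $C$. If $d_q$ is one of the $f_i$, then $\|v_q\|=d(q,x)+O(\delta)$.
\end{lemma}

\begin{proof}
Define $F$ on $B_{2\rho}(x)$ by the same formula. Let $T=T^q_s$ and $y,Ty\in B_{2\rho}(x)$, so that $s\le4\rho$. The measures $T_*\mu_y^R$ and $\mu^R_{Ty}$ are concentrated on $B_{CR}(x)$, where $f_i$ has oscillation at most $CR$. By Lemma~\ref{fill}(i),
\[
\int f_i\,d\mu^R_{Ty}-\int f_i\,d\mu_y^R=\int(f_i\circ T-f_i)\,d\mu^R_y+O(Rs).
\]
The integrand on the right is $O(s)$. By Lemma~\ref{fill}(ii), replacing $\mu^R_y$ by $\mu^R_x$ there costs $O(s\rho/R)$. Hence
\begin{equation}\label{increment}
\begin{gathered}
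F(T_s^qy)-F(y)=w_q(s)+O(\delta s),\\
\text{where}\quad w_q(s)=\Big(\int(f_i\circ T^q_s-f_i)\,d\mu^R_x\Big)_{i\in I}.
\end{gathered}
\end{equation}
The vector $w_q(s)$ does not depend on $y$. By \eqref{speed},
\[
\|w_q(s)\|\le(1-e^{-s})\int d_q\,d\mu^R_x=s\,\big(d(q,x)+O(R)\big),
\]
with equality if $d_q$ is one of the $f_i$.

Put $s_0=\rho/4$ and $v_q=F(T^q_{s_0}x)/s_0$. Summing \eqref{increment} along the orbit of $x$ in steps of size $\sigma$ gives
\[
s_0v_q=\lfloor s_0/\sigma\rfloor\, w_q(\sigma)+O(\delta s_0)+O(\sigma).
\]
So $w_q(\sigma)/\sigma=v_q+O(\delta)$ for all sufficiently small $\sigma$. This proves the assertions about $\|v_q\|$.

Finally, if $y,T^q_sy\in B_\rho(x)$, the orbit between these points is a geodesic and stays in $B_{2\rho}(x)$. Summing \eqref{increment} along it in sufficiently small equal steps gives $F(T^q_sy)-F(y)=sv_q+O(\delta s)$.
\end{proof}

\begin{lemma}\label{span}
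Let $G$ be $\delta$-affine with velocities $g_q$. Given $q_1,\dots,q_k\in Q$ and $a_1,\dots,a_k\in\R$, there are $q\in Q$ and $0\le s\le C_k\sum|a_i|$ such that
\[
\Big\|\sum a_ig_{q_i}-sg_q\Big\|\le C_k\,\delta\sum|a_i|.
\]
Here $C_k$ depends only on $k$.
\end{lemma}

\begin{proof}
First consider $ag_{q_1}-bg_{q_2}$ with $a,b\ge0$. By homogeneity we may assume that $a$ and $b$ are small. By \eqref{trans} and \eqref{speed2}, we have $T^{q_1}_ax=T^q_s(T^{q_2}_bx)$ for some $q$ and some $s\le3(a+b)$. Applying $G$ gives
\[
\|ag_{q_1}-bg_{q_2}-sg_q\|\le4\delta(a+b).
\]
The case $a=0$ allows us to change signs. The general case follows by induction on $k$.
\end{proof}

\begin{proposition}\label{chart}
There is $\rho_0=\rho_0(\Lambda)>0$ with the following property. For $x\in B_{1/2}(o)$ and $\rho\le\rho_0$, there are a normed space $E$ of dimension at most $C$ and a map $\phi=\phi_{x,\rho}\colon B_\rho(x)\to E$ with $\phi(x)=0$ such that:
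\begin{itemize}
\item[(i)] $\phi$ is $C\sqrt\rho$-affine, with velocities $e_q$ of norm $d(q,x)+O(\sqrt\rho)$.
\item[(ii)] $\phi$ is a $(1+C\sqrt\rho)$-bi-Lipschitz embedding.
\item[(iii)] $\phi(B_r(y))\supset B_{r/2}(\phi(y))$ whenever $B_r(y)\subset B_\rho(x)$.
\item[(iv)] Let $G$ be $\delta$-affine on $B_\rho(x)$, with $\delta\ge\sqrt\rho$ and velocities of norm at most $M$, where $M\ge1$. Then $\Lip(G-A\phi)\le CM\delta$ for some linear map $A$.
\end{itemize}
\end{proposition}

\begin{proof}
\textbf{1.} Apply Lemma~\ref{average} to the family $(d_p)_{p\in Q}$ with $R=\sqrt\rho$. We get a $CR$-affine map $F$ whose velocities satisfy $\|v_q\|=d(q,x)+O(R)\in[1,3]$. Any two points of $B_\rho(x)$ have the form $y$ and $T^q_sy$. By \eqref{speed},
\[
\|F(T^q_sy)-F(y)\|=s\,\big(d(q,x)+O(R)\big)=(1+O(R))\,d(y,T^q_sy).
\]
So $F$ is $(1+CR)$-bi-Lipschitz.

\textbf{2.} Choose $q_1,q_2,\dots$ for as long as possible so that the distance from $v_{q_j}$ to the span of its predecessors is at least $\|v_{q_j}\|/2$. For small $s$, the points $T^{q_j}_sx$ lie in $B_{3s}(x)$ and are $s/4$-separated. By \eqref{BG} the process stops after $n\le C$ steps. Let $E$ be the span of $v_{q_1},\dots,v_{q_n}$. By construction,
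\begin{equation}\label{basis}
\sum|a_i|\le C\Big\|\sum a_iv_{q_i}\Big\|,\qquad \dist(v_q,E)\le\tfrac12\|v_q\|\quad\text{for all }q\in Q.
\end{equation}

The second estimate can be improved. Let $e$ be a point of $E$ nearest to $v_q$, and put $D=\|v_q-e\|$. By Lemma~\ref{span} and \eqref{basis}, we have $v_q-e=sv_{q'}+O(R)$ for some $s$ and $q'$. Hence
\[
D=\dist(v_q-e,E)\le\tfrac12\|sv_{q'}\|+CR\le\tfrac12D+CR,
\]
so $D\le CR$.

Let $P\colon\ell^\infty(Q)\to E$ be a linear projection of norm at most $n$. Put $\phi=P\circ F$ and $e_q=Pv_q$. Then $e_q=v_q+O(R)$, which gives (i). The computation in step 1 now gives (ii).

\textbf{3.} Let $B_r(y)\subset B_\rho(x)$, and let $e\in E$ satisfy $l=\|e-\phi(y)\|<r/2$. By Lemma~\ref{span} and \eqref{basis}, there are $q$ and $s\le Cl$ with $\|e-\phi(y)-se_q\|\le CRl$. The point $y_1=T^q_sy$ then satisfies
\[
d(y,y_1)\le(1+CR)\,l,\qquad \|e-\phi(y_1)\|\le CRl.
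\]
If $\rho_0$ is small, repeating this step produces a sequence which converges to a preimage of $e$ in $B_r(y)$. This proves (iii).

\textbf{4.} Let $g_q$ be the velocities of $G$. Define $A$ on the basis $e_{q_i}=v_{q_i}$ by $Ae_{q_i}=g_{q_i}$, so that $\|A\|\le CM$. The pair $(\phi,G)$ is $C\delta$-affine with velocities $(e_q,g_q)$. If $e_q=\sum a_ie_{q_i}$, then by Lemma~\ref{span}
\[
(0,\,g_q-Ae_q)=(e_q,g_q)-\sum a_i(e_{q_i},g_{q_i})=s\,(e_{q'},g_{q'})+O(\delta)
\]
for some $s$ and $q'$. The first component shows that $s\le C\delta$. The second then gives $\|g_q-Ae_q\|\le CM\delta$. So $G-A\phi$ changes by at most $CM\delta s$ between $y$ and $T^q_sy$. Now (iv) follows from \eqref{trans} and \eqref{speed2}.
\end{proof}

\begin{corollary}\label{spheres}
A locally tame space satisfies the hypothesis of Proposition~\ref{boundary}.
\end{corollary}

\begin{proof}
By Proposition~\ref{chart}, an inner point $z$ is an $n$-manifold point for some $n$. Let $r$ be small and let $o\in S_r(z)$. Rescale so that $r=2$. By Lemma~\ref{extend} applied at $z$, condition \eqref{normalize} holds at $o$, and now $z\in Q$.

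Let $\phi=\phi_{o,\rho}$ with $\rho$ small. The function $g=d_z\circ\phi^{-1}$ is $2$-Lipschitz. By \eqref{speed} and Proposition~\ref{chart}(i), it satisfies $g(e+se_z)\le g(e)-s$ for $e$ near $0$ and small $s\ge0$. Its level set through $0$ is therefore locally a Lipschitz graph over a hyperplane transverse to $e_z$.
\end{proof}

\section{MCP+Busemann implies Finsler}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{tame}]
\textbf{1.} By Section~\ref{sec:prelim}, $X$ satisfies \eqref{top}. Corollary~\ref{spheres} and Proposition~\ref{boundary} show that $X$ is an $n$-manifold with boundary, with convex interior of full measure. For the remaining assertions, fix $o\in\Int X$ and normalize as in \eqref{normalize}.

\textbf{2.} The transition maps between the charts $\phi_{y,r}$ need not be differentiable. We will construct better charts by combining all scales. For a ball $B=B_r(y)$ and a Lipschitz map $u$ from $B$ to a finite-dimensional normed space, put
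\[
\alpha(u,B)=\min_{A\text{ linear}}\Lip(u-A\phi_{y,r}).
\]
This is a seminorm in $u$. By Proposition~\ref{chart}(iv),
\begin{equation}\label{a1}
\alpha(\phi_{y',r'},B)\le C\sqrt{r'}\qquad\text{if } B\subset B_{r'}(y'),\ r\le r'\le\rho_0.
\end{equation}
Expanding at the center of $B$, we obtain for scalar $f$ and for a $C^2$ map $G$
\begin{align}
\alpha(fu,B)&\le\sup_B|f|\,\alpha(u,B)+\sup_B\|u\|\,\alpha(f,B)+2r\Lip f\,\Lip u,\label{a2}\\
\alpha(G\circ u,B)&\le\|DG\|_\infty\,\alpha(u,B)+r\,\|D^2G\|_\infty(\Lip u)^2.\label{a3}
\end{align}

\emph{Claim:} There is a bi-Lipschitz chart $u$ near $o$ such that $\alpha(u,B_r(y))\le C\sqrt r$ for all $y$ near $o$ and all small $r$.

Let $\tau\le1/100$ and $\rho\le\rho_0$ be constants to be chosen. Put $r_j=\tau^j\rho$, and let $O_j$ be the ball about $o$ of radius $\rho-r_1-\dots-r_j$. We define maps $u_j$ on $O_j$, starting with $u_0=\phi_{o,\rho}$. Let $\eta_j$ be the supremum of $\alpha(u_j,B)$ over balls $B\subset O_j$ of radius $r_{j+1}$. By \eqref{a1}, $\eta_0\le C\sqrt{r_0}$.

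Suppose $u_j$ is given, with $\Lip u_j\le2$ and $\eta_j\le1$. Write $r=r_{j+1}$. Take a maximal $r/10$-separated set $\{y_a\}$ in $O_{j+1}$ and put $\phi_a=\phi_{y_a,r}$. Choose linear maps $A_a$ so that the maps
\[
\ell_a=u_j(y_a)+A_a\phi_a
\]
satisfy $\Lip(\ell_a-u_j)\le\eta_j$ on $B_r(y_a)$. Then $\|A_a\|\le C$.

Let $b_a\ge 0$ be a smooth function of $\phi_a$ which equals $1$ where $\|\phi_a\|\le r/8$ and vanishes where $\|\phi_a\|\ge r/4$. We choose it with first and second derivatives bounded by $C/r$ and $C/r^2$, and extend it by zero. The supports have bounded overlap, and $\sum b_a\ge1$ on $O_{j+1}$. Define
\[
\chi_a=\frac{b_a}{\sum_{a'}b_{a'}},\qquad u_{j+1}=\sum_a\chi_a\ell_a .
\]
Since $u_{j+1}-u_j=\sum\chi_a(\ell_a-u_j)$ and $\|\ell_a-u_j\|\le r\eta_j$ on $B_r(y_a)$, we have
\begin{equation}\label{step}
\sup\|u_{j+1}-u_j\|\le r\eta_j,\qquad\Lip(u_{j+1}-u_j)\le C\eta_j.
\end{equation}

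Let $B\subset O_{j+1}$ be a ball of radius $\tau r$. It meets the support of $b_a$ for at most $C$ indices $a$, and for these $B\subset B_r(y_a)$. Fix one such index $a_0$ and write
\[
u_{j+1}=\ell_{a_0}+\sum_a\chi_a(\ell_a-\ell_{a_0})\quad\text{on }B.
\]
The differences $\ell_a-\ell_{a_0}$ are bounded by $2r\eta_j$ and are $2\eta_j$-Lipschitz on $B$. By \eqref{a1} and \eqref{a3},
\[
\alpha(\ell_a,B)\le C\sqrt r,\qquad \alpha(\chi_a,B)\le C(\sqrt r+\tau)/r.
\]
So \eqref{a2} yields
\[
\eta_{j+1}\le C_1\sqrt{r_{j+1}}+C_1\tau\eta_j,
\]
where $C_1$ depends only on $\Lambda$.

Fix $\tau$ with $C_1\tau\le\sqrt\tau/2$. Then $\eta_j\le C\sqrt{r_j}$ at every stage. If $\rho$ is small, this bound and \eqref{step} ensure that $\Lip u_j\le2$ and $\eta_j\le1$ throughout the construction. The maps $u_j$ converge on $B_{\rho/2}(o)$ to a map $u$ with $\Lip(u-u_j)\le C\sqrt{r_j}$.

The case $j=0$ shows that $u$ is bi-Lipschitz when $\rho$ is small. It is open by invariance of domain. The bound on $\alpha(u,B)$ follows for the radii $r_j$, and then for all small radii by \eqref{a1}. This proves the claim.

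\textbf{3.} We check that these charts form the required atlas. Let $u'$ be a second one, built near a point $o'$ from maps $\phi'$. We work near a point of the overlap, and in this step constants may also depend on the two normalizations.

Each $\phi'$ on a ball of radius $r$ is a bounded linear image of averages of $1$-Lipschitz functions over balls of radius comparable to $\sqrt r$. By Lemma~\ref{average}, it is therefore $C\sqrt r$-affine with respect to $Q=S_2(o)$ as well. By Proposition~\ref{chart}(iv) and the claim, on each small ball $B_r(y)$ there are linear maps $A$ and $A'$ with
\[
\Lip(u-A\phi_{y,r})+\Lip(u'-A'\phi_{y,r})\le C\sqrt r.
\]
The charts are bi-Lipschitz and open, so $A$, $A'$ and their inverses are uniformly bounded.

It follows that on small balls of radius $r$, the map $u'\circ u^{-1}$ differs from a linear map by a $C\sqrt r$-Lipschitz map. Its weak derivative thus has oscillation at most $C\sqrt r$ on such balls. So $u'\circ u^{-1}$ is $C^{1,1/2}$.

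Similarly, the norm $\mathcal N_{y,r}(v)=\|A^{-1}v\|$ satisfies
\begin{equation}\label{finsler}
d(y',y'')=(1+O(\sqrt r))\,\mathcal N_{y,r}\big(u(y')-u(y'')\big)\qquad\text{for }y',y''\in B_r(y).
\end{equation}
Hence the norms belonging to two intersecting balls of radius at most $r$ agree up to a factor $1+O(\sqrt r)$. As $r\to0$, the norms $\mathcal N_{y,r}$ converge to norms $\mathcal N_y$ which are $\frac12$-H\"older in $y$. By \eqref{finsler}, lengths of curves for $\mathcal N$ and for $d$ coincide. Since $\Int X$ is convex, $\mathcal N$ induces $d$.

\textbf{4.} By step 3, $\Hn(B_r(y))/(\omega_nr^n)\to1$ as $r\to0$, locally uniformly on $\Int X$. Put
\[
\theta_r(y)=\frac{m(B_r(y))}{\omega_nr^n}.
\]
By Fubini's theorem, $\int_{B_{1/4}(o)}\theta_r\,d\Hn$ stays between two positive constants as $r\to0$. By \eqref{loglip}, the functions $\log\theta_r$ are $\Lambda'$-Lipschitz on $B_1(o)$. So they are uniformly bounded there, and $m$ is comparable to $\Hn$ near $o$.

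By the Lebesgue differentiation theorem, $\theta_r$ converges almost everywhere to the density of $m$. By equicontinuity it converges everywhere near $o$. The limit $\theta$ is positive, and $\log\theta$ is $\Lambda'$-Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We saw in Section~\ref{sec:prelim} that $X$ is locally tame, so Theorem~\ref{tame} applies. The condition $MCP(K,N)$ gives $m(B_r(y))\ge c(y)\,r^N$ for small $r$. At an interior point $m(B_r(y))$ is comparable to $r^n$, so $n\le N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rigid}]
All points of $X$ are inner. By Lemma~\ref{extend} with $U=X$, every geodesic extends beyond its endpoint. By completeness it extends to a ray. Thus \eqref{normalize} holds at a fixed point $o$ for every rescaled metric $\lambda d$, with the same $\Lambda$.

Apply Proposition~\ref{chart} with $\rho\to0$ and $\rho/\lambda\to\infty$. In the original metric, we obtain $(1+\eps_j)$-bi-Lipschitz maps of balls $B_{R_j}(o)$ into normed $n$-spaces, where $\eps_j\to0$ and $R_j\to\infty$. They send $o$ to $0$, and their images contain the balls of radius $R_j/2$ about $0$. A subsequence converges to an isometry of $X$ onto a normed space. By \eqref{loglip}, $\log\theta$ is $\Lambda'\lambda$-Lipschitz on $B_{1/\lambda}(o)$ for every $\lambda>0$. So $\theta$ is constant.
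\end{proof}

\section{RCD+unique geodesics implies manifold}\label{sec:rcd}

Besides compactness and stability of the $RCD$ condition, and the fact that it implies $MCP(K,N)$, we use three known results.
\begin{itemize}
\item[(a)] $RCD(K,N)$ spaces with $N<\infty$ are non-branching \cite{De}.
\item[(b)] An $RCD(0,N)$ space is isometric to $\R^k\times Z$, where $k\le N$ and $Z$ contains no line. This is the iterated splitting theorem \cite{Gi}.
\item[(c)] For each $k\ge1$ there is $\eta>0$ with the following property. Suppose that in a complete metric space, all sufficiently small balls $B_r(y)$ with $y$ near $z$ are within Gromov--Hausdorff distance $\eta r$ of the $r$-ball in $\R^k$. Then $z$ is a $k$-manifold point \cite[Theorem A.1.1]{CC}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{rcd}]
By (a) and local doubling, $X$ satisfies \eqref{top}. It also satisfies \eqref{M} locally. So it suffices to verify the hypothesis of Proposition~\ref{boundary}. Let $z$ be inner, and let $\eps$ be given by Lemma~\ref{extend}.

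\textbf{1.} Consider a pointed limit $Y$ of $(X,d/r_j,y_j)$, where $y_j\in B_{\eps/2}(z)$ and $r_j\to0$. It carries an $RCD(0,N)$ measure. By Lemma~\ref{extend}, any two of its points lie on a line. Write $Y=\R^k\times Z$ as in (b). A line through two points of $\{0\}\times Z$ would lie in $\{0\}\times Z$, so $Z$ is a point.

Hence for every $\eta>0$, all sufficiently small balls $B_r(y)$ with $y\in B_{\eps/2}(z)$ are $\eta r$-close to Euclidean balls of some dimension $k(y,r)\le N$. If $\eta$ is small, this dimension is locally constant in $(y,r)$, and so equals a constant $n\ge1$. By (c), $z$ is an $n$-manifold point.

\textbf{2.} Let $\Sigma=S_l(z)$ with $l<\eps/2$, and take $y_j\in\Sigma$ above. Along a subsequence, the functions $(d_z-l)/r_j$ converge to a $1$-Lipschitz function $\beta$ on $Y=\R^n$. The geodesics $[zy_j]$ extend by length $\eps$, so $\beta$ grows at unit rate along a line through the origin. A $1$-Lipschitz function on Euclidean space with this property and with $\beta(0)=0$ is the orthogonal projection to that line.

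A point $w$ near $\Sigma$ lies at distance $|d_z(w)-l|$ from $\Sigma$, as one sees by shortening or extending $[zw]$. Therefore the rescaled copies of $\Sigma$ converge to the hyperplane $\{\beta=0\}$. If $n\ge2$, then (c) applies to $\Sigma$ with the restricted metric, and $\Sigma$ is an $(n-1)$-manifold. If $n=1$, then $\Sigma$ is finite, since otherwise we could rescale by the distances between pairs of its points and obtain a limit with two points.
\end{proof}

\begin{thebibliography}{MMR}

\bibitem[An]{An} P.~D. Andreev, \emph{Normed space structure on a Busemann G-space of cone type}, Math. Notes \textbf{101} (2017).

\bibitem[BCK]{BCK} T.~Banakh, R.~Cauty and A.~Karassev, \emph{Homotopical and homological $Z_n$-sets}, Topology Proc. \textbf{38} (2011).

\bibitem[CC]{CC} J.~Cheeger and T.~H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. \textbf{46} (1997).

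\bibitem[De]{De} Q.~Deng, \emph{H\"older continuity of tangent cones in $RCD(K,N)$ spaces and applications to nonbranching}, Geom. Topol. \textbf{29} (2025).

\bibitem[FG]{FG} T.~Fujioka and S.~Gu, \emph{Finsler structure of Busemann G-spaces}, arXiv:2606.13346.

\bibitem[FT]{FT} T.~Fujioka and K.~Tashiro, \emph{Busemann and MCP}, arXiv:2602.05740.

\bibitem[Gi]{Gi} N.~Gigli, \emph{The splitting theorem in non-smooth context}, arXiv:1302.5555.

\bibitem[HZ]{HZ} S.~Honda and R.~Zhang, \emph{Regularity and structure of spaces with synthetic Ricci bounds and positive injectivity radius}, arXiv:2608.16021.

\bibitem[Ju]{Ju} N.~Juillet, \emph{Geometric inequalities and generalized Ricci bounds in the Heisenberg group}, Int. Math. Res. Not. (2009).

\bibitem[KK]{KK} V.~Kapovitch and C.~Ketterer, \emph{CD meets CAT}, J. Reine Angew. Math. \textbf{766} (2020).

\bibitem[KKK]{KKK} V.~Kapovitch, M.~Kell and C.~Ketterer, \emph{On the structure of RCD spaces with upper curvature bounds}, Math. Z. \textbf{301} (2022).

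\bibitem[KR]{KR} C.~Ketterer and T.~Rajala, \emph{Failure of topological rigidity results for the measure contraction property}, Potential Anal. \textbf{42} (2015).

\bibitem[Li]{Li} S.~Li, \emph{The measure contraction property and rectifiability}, arXiv:2610.39083.

\bibitem[LS]{LS} A.~Lytchak and V.~Schroeder, \emph{Affine functions on $CAT(\kappa)$-spaces}, Math. Z. \textbf{255} (2007).

\bibitem[MMR]{MMR} M.~Magnabosco, A.~Mondino and T.~Rossi, \emph{On the rectifiability of $CD(K,N)$ and $MCP(K,N)$ spaces with unique tangents}, arXiv:2505.01151.

\bibitem[Oh]{Oh} S.~Ohta, \emph{On the measure contraction property of metric measure spaces}, Comment. Math. Helv. \textbf{82} (2007).

\bibitem[OS]{OS} Y.~Otsu and T.~Shioya, \emph{The Riemannian structure of Alexandrov spaces}, J. Differential Geom. \textbf{39} (1994).

\bibitem[St]{St} K.-T. Sturm, \emph{On the geometry of metric measure spaces. II}, Acta Math. \textbf{196} (2006).

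\end{thebibliography}

\end{document}
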